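\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\agr}{\mathrm{agr}}
\newcommand{\EC}{\textsc{Exact Cover}}

\title{Tight Hardness of Approximation for Optimal Hopsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Random sampling gives every $n$-vertex graph an exact hopset with $n$ edges and hopbound $\widetilde O(\sqrt n)$. Many graphs have far better hopsets, and recent work asks whether these can be found efficiently. We show that they cannot, unless $P=NP$. For every $\eps>0$ there is a $\delta>0$ such that it is NP-hard to distinguish weighted graphs that have an exact hopset with $n$ edges and hopbound $n^{\eps}$ from those in which every exact hopset with $n^{1+\delta}$ edges has hopbound at least $n^{1/2-\eps}$. This holds for both directed and undirected graphs. More generally, for every budget of $s=n^\gamma$ edges with $0<\gamma<2$, we give matching upper and lower bounds on the exponent of the approximation ratio for the hopbound: the threshold is $\min\{\sqrt s,\,n/\sqrt s\}$.

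For shortcut sets, transitive-closure spanners, and directed hopsets of any stretch, we prove the linear-size statement with $n^{1/4-\eps}$ in place of $n^{1/2-\eps}$. Polynomial hardness for these problems was known only under the Projection Games Conjecture, with a small unspecified exponent. Our construction also raises the existential lower bound for shortcut sets of size near-linear in the number of \emph{edges} from $n^{2/9}$ to $n^{1/4-o(1)}$.
\end{abstract}

\section{Introduction}

A hopset for a graph $G$ is a set $H$ of extra edges that changes no distance, but lets every connected pair be joined by a path with few edges. The permitted number of edges is the \emph{hopbound} $\beta$, and the permitted multiplicative error in length is the \emph{stretch}. Stretch $1$ gives \emph{exact hopsets}, and unbounded stretch gives \emph{shortcut sets}. Since the work of Ullman and Yannakakis~\cite{UY91} and Cohen~\cite{Coh00}, these objects have been a standard tool for parallel and distributed shortest paths, where $|H|$ governs the work and $\beta$ governs the number of rounds.

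The worst-case behavior of exact hopsets is well understood. The folklore construction samples $\sqrt s$ vertices and joins all pairs of them. This uses $s$ edges and gives hopbound $\widetilde O(n/\sqrt s)$, and Bodwin and Hoppenworth~\cite{BH23} proved it optimal on some weighted graphs. But it treats all graphs alike. A particular input may have a linear-size hopset with a tiny hopbound, and then we would like to find one.

Dinitz, Koranteng, and Nazari~\cite{DKN25} introduced the optimization version of hopsets with this motivation. For a prescribed hopbound, they approximate the minimum size within $\widetilde O(n^{4/5+\eps})$, and they prove $2^{\log^{1-\eps}n}$ hardness in directed graphs. Their lower bound depends on enforcing the hopbound strictly: its graphs have hopbound $\beta+2$ with no added edges. Chalermsook, Jiang, Mukhopadhyay, and Nanongkai~\cite{CJMN25} allow both parameters to be violated. Assuming the Projection Games Conjecture (PGC), they show that for some small $\eps_0>0$, shortcut sets cannot be approximated within $n^{\eps_0}$ in both size and hopbound.

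These results leave the motivating question open. They are consistent with an algorithm that always comes within $n^{0.1}$ of the best hopbound, which would be a large improvement over the worst-case constructions. They also do not apply to undirected graphs. In this paper we settle the question for exact hopsets. For budgets that are at least linear, \emph{no efficient algorithm beats folklore sampling by a polynomial factor, even on inputs promised to have a nearly perfect hopset}, unless $P=NP$.

\subsection{Our Results and Techniques}

Let $\beta^*(G,s)$ be the smallest hopbound of an exact hopset for $G$ with at most $s$ edges, and let
\[
\rho(n,s)=\min\{\sqrt s,\ n/\sqrt s\}.
\]
We show that $\rho(n,s)$ is the approximation threshold for $\beta^*$. Table~\ref{tab:results} compares our lower bounds with earlier ones.

\begin{table}[h]
\centering\small
\begin{tabular}{|c|c|c|c|c|}
\hline
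\textbf{Object} & \textbf{Hopbound factor} & \textbf{Size factor} & \textbf{Assumption} & \textbf{Source}\\ \hline
Directed, any stretch & $1$ & $2^{\log^{1-\eps}n}$ & $NP\not\subseteq QP$ & \cite{DKN25}\\ \hline
Shortcut sets, TC-spanners & $n^{\eps_0}$ & $n^{\eps_0}$ & PGC & \cite{CJMN25}\\ \hline
Exact, directed or undirected & $\rho(n,s)\,n^{-\eps}$ (tight) & $n^{\delta}$ & $P\ne NP$ & Thm.~\ref{thm:exact}\\ \hline
Directed, any stretch; TC-spanners & $n^{1/4-\eps}$ & $n^{\delta}$ & $P\ne NP$ & Thm.~\ref{thm:shortcut}\\ \hline
\end{tabular}
\caption{Pairs of approximation factors that cannot be achieved together in polynomial time. Here $\eps>0$ is arbitrary, $\delta>0$ depends on $\eps$ and on the exponent of the budget, and $QP$ is quasi-polynomial time.}
\label{tab:results}
\end{table}

\subsubsection{Upper Bound}

For $s\ge n$ the following is just the folklore construction. Smaller budgets need one additional hitting set computation.

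\begin{theorem}\label{thm:alg}
There is a deterministic polynomial-time algorithm that, given a directed or undirected graph $G$ and a budget $1\le s\le n^2$, returns an exact hopset with at most $s$ edges and hopbound $O(\rho(n,s)\log^2 n)\cdot\beta^*(G,s)$.
\end{theorem}

\subsubsection{Lower Bounds}

Our main result is that the exponent in Theorem~\ref{thm:alg} is optimal at every budget, even for algorithms that exceed the budget by a small polynomial factor.

\begin{theorem}\label{thm:exact}
For every rational $\gamma\in(0,2)$ and every $\eps>0$ there is a $\delta>0$ with the following property. Given an $n$-vertex graph $G$ with at most $s=\lfloor n^\gamma\rfloor$ edges and polynomially bounded positive integer lengths, it is NP-hard to distinguish between these cases:
\begin{itemize}
\item \emph{(Yes)} $\beta^*(G,s)\le n^{\eps}$.
\item \emph{(No)} $\beta^*(G,sn^{\delta})\ge \rho(n,s)\,n^{-\eps}$.
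\end{itemize}
This holds for directed acyclic graphs and for undirected graphs.
\end{theorem}

The same construction handles arbitrary stretch in directed graphs.

\begin{theorem}\label{thm:shortcut}
For every $\eps>0$ there is a $\delta>0$ with the following property. Given an $n$-vertex directed acyclic graph $G$ with at most $n$ edges and polynomially bounded positive integer lengths, it is NP-hard to distinguish between these cases:
\begin{itemize}
\item \emph{(Yes)} $G$ has an exact hopset with at most $n$ edges and hopbound $n^\eps$.
\item \emph{(No)} Every shortcut set for $G$ with at most $n^{1+\delta}$ edges has hopbound at least $n^{1/4-\eps}$.
\end{itemize}
\end{theorem}

Since $G$ has at most $n$ edges, Theorem~\ref{thm:shortcut} also applies to transitive-closure spanners (TC-spanners), in which the original edges must be paid for. It therefore replaces the PGC by $P\neq NP$ in the bicriteria hardness of~\cite{CJMN25}, and raises the hopbound exponent from $\eps_0$ to $1/4-\eps$. A larger exponent would improve the best known existential lower bound for linear-size shortcut sets~\cite{BH23,VXX24}. The two theorems also show that the size minimization problem of~\cite{DKN25} is NP-hard to approximate within $n^{\delta}$, in directed graphs for every stretch and in undirected graphs for stretch $1$.

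One ingredient of the reduction has a purely existential consequence. A work-efficient algorithm on an $m$-edge graph can afford about $m$ additional edges. For this budget the known lower bounds were $n^{2/9}$ for shortcut sets~\cite{HXX25} and about $n^{1/3}$ for weighted exact hopsets (see~\cite{HRZ26}).

\begin{theorem}\label{thm:exist}
For every sufficiently small $\eps>0$ there are arbitrarily large directed graphs, with $n$ vertices and $m$ edges, in which every shortcut set of size $m^{1+\eps}$ has hopbound at least $n^{1/4-O(\eps)}$. For exact hopsets in weighted directed or undirected graphs, the same holds with $n^{1/2-O(\eps)}$.
\end{theorem}

We do not optimize $\delta$, which is very small, so the best approximation ratio for the \emph{size} remains open. Our lower bounds also do not cover constant hopbounds, or constant stretch greater than $1$ in undirected graphs.

\paragraph{Technical Overview.}
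We describe graphs through parametric shortest paths. Each edge of a small layered graph has a displacement $v$ and a weight $w$, and the final graph keeps a copy of each vertex for every accumulated displacement. A path minimizing $w-\theta v$ becomes a shortest path in the final graph. Thus the two endpoints of a pair fix a number $\theta$, and every gadget along the way can read $\theta$ although no vertex stores it.

A \emph{selector} is a gadget that uses digits of $\theta$ to choose a demand in a hard connectivity instance. We replace each vertex of that instance by a long \emph{wire}. A shortest path may use any sequence of wires that connects the chosen demand, so in a Yes instance it suffices to put hopset edges across few wires. Each wire is in turn a series of smaller copies of the whole construction. The recursion has a constant number $c$ of levels and a large branching factor $b$. The hopbound is about $b$ in the Yes case and about $b^c$ in the No case, in a graph with about $b^{2c}$ vertices. Three difficulties arise.

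First, the levels must have equal cost in the Yes case, and the graph itself should fit in the same budget. This calls for many more shortest paths than edges. The usual tool for that, the alternation product, adds a dimension and loses in the exponent. Our selectors instead have many more optimal routes than edges while using a single parameter. This alone gives Theorem~\ref{thm:exist}.

Second, a hopset must serve all pairs, including those whose shortest paths are optimal for no $\theta$. An exchange argument shows that every shortest path agrees with a single $\theta$ in all but a few gadgets.

Third, in the No case a solution can concentrate its short edges in a few wires and route paths through those. We prevent this by making the hardness gap at each level larger than the entire instances used above it. This needs a problem with gap $L$ and size polynomial in $L$, which is not known for Label Cover. We construct such a problem directly from \EC.

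\subsection{Related Work}

Hesse~\cite{Hes03} proved the first polynomial existential lower bound for shortcut sets, and improvements include~\cite{HP21,BH23,VXX24,HXX25}. Linear-size shortcut sets and directed $(1+\eps)$-hopsets with hopbound $\widetilde O(n^{1/3})$ were constructed in~\cite{KP22,BW23}. Haeupler, Roeyskoe, and Zhang~\cite{HRZ26} reach the exponent $1/4$ at budget $\widetilde O(m)$ for the restricted class of certified shortcuts; Theorem~\ref{thm:exist} needs no such restriction. Hardness for TC-spanners of constant diameter is due to~\cite{BGJRW12}. The work closest to ours is~\cite{CJMN25}, which composes a Label Cover gadget with a Hesse-type graph at a single scale.

We use several known ideas. Staggering the turning points of paths, so that few of them share a long segment, comes from~\cite{BH23} and its deterministic version in~\cite{VXX24}. That a graph can have many more parametric shortest paths than edges was shown by Carstensen~\cite{Car83} and, with small coefficients, by Mulmuley and Shah~\cite{MS01}; our selector is a three-step construction in their spirit. Our exchange argument is of the kind used for proximity in integer programming~\cite{EW20}. Removing edge directions by adding a large length per layer appears in~\cite{HXX25}. Section~\ref{sec:gap} combines Behrend's spheres~\cite{Beh46}, the Johnson bound for Reed--Solomon codes, and the bilinear extractor estimate of Chor and Goldreich~\cite{CG88}. Direct algebraic reductions have recently given polynomial hardness for the closest vector problem as well (see~\cite{Gao26}), but we do not use those results.

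\section{Preliminaries}

All lengths are positive, and $d_G$ denotes distance in $G$.

\begin{definition}[Hopset]
A hopset for $G$ is a set $H$ of edges $(u,u')$, where $u$ reaches $u'$ and the edge has length $d_G(u,u')$. It has hopbound $\beta$ at stretch $\alpha$ if, whenever $u$ reaches $u'$, some $u$--$u'$ path in $G\cup H$ has at most $\beta$ edges and length at most $\alpha\, d_G(u,u')$.
\end{definition}

A directed graph is \emph{layered} if its vertices are partitioned into numbered layers and every edge goes from one layer to the next.

\begin{definition}[Labeled Graph]
A labeled graph is a layered graph, possibly with parallel edges, in which each edge has a \emph{label} $(v,w)$ of nonnegative integers, called its \emph{displacement} and its \emph{weight}. Labels add along paths. The \emph{$\theta$-cost} of a path with label $(v,w)$ is $w-\theta v$. A path is \emph{$\theta$-optimal} if it minimizes the $\theta$-cost among paths with the same endpoints.
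\end{definition}

Throughout, $\theta$ is a real number that is not an integer. If $\Pi$ is $\theta$-optimal, then any path with the same endpoints, the same displacement, and no larger weight is also $\theta$-optimal and has the same label as $\Pi$.

\begin{definition}[Lift]
Let $Q$ be a labeled graph, and let $X$ and $Z$ exceed the displacement and the weight, respectively, of every path in $Q$. Let the set of \emph{positions} $\X$ be $\Z_X$ or $\Z_X\times\Z_Z$. The lift of $Q$ to $\X$ has vertex set $V(Q)\times\X$. For each edge from $u$ to $u'$ with label $(v,w)$ and each $x\in\X$, it has an edge from $(u,x)$ to $(u',x+v)$ in the first case, and to $(u',x+(v,w))$ in the second.
\end{definition}

A path of $Q$ and a starting position determine a path of the lift. The endpoints of a lifted path determine its displacement, and in the second case also its weight.

\section{Approximating the Hopbound}

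In this section we prove Theorem~\ref{thm:alg}.

\begin{proof}
We may assume that $\beta=\beta^*(G,s)$ is known, since we can try every value and keep the best output. Let $H^*$ be an optimal hopset, and let $h(u,u')$ be the fewest edges on a shortest $u$--$u'$ path in $G$. For each reachable pair with $h(u,u')>\beta+1$, let
\[
C(u,u')=\{x\ne u:\ d_G(u,x)+d_G(x,u')=d_G(u,u')\text{ and } h(u,x)\le\beta+1\}.
\]
The endpoints of $H^*$ hit all of these sets. Indeed, let $y$ be the second vertex of a shortest $u$--$u'$ path. Then $h(y,u')>\beta$, so a shortest $y$--$u'$ path with at most $\beta$ edges in $G\cup H^*$ must use $H^*$. The vertex at which it first does so lies in $C(u,u')$.

The greedy algorithm therefore finds a hitting set $R$ of size $O(\min\{s\log n,n\})$. Applying the hitting property repeatedly, we obtain for each reachable pair a sequence $u,x_1,\dots,x_k,u'$ along a shortest path. The $x_i$ are distinct vertices of $R$, and consecutive terms have $h\le\beta+1$.

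Let $t=\lceil |R|\ln(4n^2)/\lfloor\sqrt s\rfloor\rceil$. From each sequence with $k>2t$, take the set of the first $t$ and the set of the last $t$ of the $x_i$. There are at most $2n^2$ such sets, so $\lfloor\sqrt s\rfloor$ greedily chosen vertices of $R$ hit them all. We return an edge for each reachable pair of chosen vertices. This uses at most $s$ edges and gives hopbound $O((t+1)\beta)=O(\rho(n,s)\log^2 n)\cdot\beta$.
\end{proof}

\section{A Polynomial Gap for Layered Connectivity}\label{sec:gap}

An \EC{} instance of size $\nu$ consists of a universe $U\subseteq\{0,\dots,\nu-1\}$ and $\nu$ subsets of it. It is a Yes instance if some of the subsets partition $U$. This problem is NP-hard~\cite{Kar72}, and by padding we may assume that $\nu$ is large. A \emph{demand} in a layered graph is a pair consisting of a first-layer vertex and a last-layer vertex that it reaches. A vertex set \emph{settles} the demand if it contains a whole path between the two. In this section we prove the following lemma.

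\begin{lemma}\label{lem:gap}
Given an \EC{} instance of size $\nu$ and an integer $L\ge2$, one can compute in time polynomial in $\nu$ and $L$ a layered graph $\Gamma$ with $r=2\nu+1$ layers, a list of demands, and an integer $1\le K\le|V(\Gamma)|$ such that:
\begin{itemize}
\item for a Yes instance, some set of at most $K$ vertices settles every demand;
\item for a No instance, every set of at most $LK$ vertices settles at most a $1/L$ fraction of the demands.
\end{itemize}
\end{lemma}

\subsection{Construction}

Let $p$ be the least prime with $p\ge180\,rL(4\nu)^{178}$. Let $q=p^{18}$, $\F=\F_q$, and $\G=\F_{q^{10}}$. View the indicator vectors of the subsets and of $U$ as the coefficient vectors of polynomials $A_1,\dots,A_\nu$ and $A^*$ over $\F$. All polynomials in this section have degree less than $\nu$. Since $p>\nu$, the input is a Yes instance exactly when $A^*$ is the sum of some of the $A_i$.

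Identify $\G$ with $\F_p^{180}$ by choosing a basis. Let $k=\lfloor p/(2\nu)\rfloor$, and let $\mathcal A$ be a largest set of vectors in $\{0,\dots,k-1\}^{180}$ with a common Euclidean norm. Then $|\mathcal A|\ge k^{178}/180\ge|\G|/p^3$. Sums of $2\nu$ such vectors do not wrap around modulo $p$. So by strict convexity,
\begin{equation}\label{eq:behrend}
a_1+\dots+a_{2\nu}=2\nu a\ \text{ with }a,a_1,\dots,a_{2\nu}\in\mathcal A\quad\Longrightarrow\quad a_1=\dots=a_{2\nu}=a.
\end{equation}

Fix a surjective $\F_p$-linear map from $\G$ to $\F^4$, and let $\omega(a)$ be the image of $a^2$ under it. The layers of $\Gamma$ are numbered $0,\dots,2\nu$, and each is a copy of $\G\times\F^3$. For $y,a\in\G$ with $\omega(a)=(z,z',\mu,\mu')$ and a polynomial $f$, define a vertex of layer $t$ by
\[
\langle y,a,f\rangle_t=\begin{cases}(y+ta,\ z,\ f(z),\ f(z')+\mu')&\text{if $t$ is odd},\\ (y+ta,\ z',\ f(z'),\ f(z)+\mu)&\text{if $t$ is even}.\end{cases}
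\]
For fixed $y,a,t$, this vertex and the pair $(f(z),f(z'))$ determine each other. Informally, it carries two fingerprints of $f$, one visible and one masked.

For all $y\in\G$, $a\in\mathcal A$, $1\le i\le\nu$, and all $f$, add the edges
\[
\langle y,a,f\rangle_{2i-2}\to\langle y,a,f\rangle_{2i-1},\qquad
\langle y,a,f\rangle_{2i-2}\to\langle y,a,f+A_i\rangle_{2i-1},\qquad
\langle y,a,f\rangle_{2i-1}\to\langle y,a,f\rangle_{2i}.
\]
Polynomials of degree at most $1$ already generate all of these edges, so this takes polynomial time. For each $(y,a)\in\G\times\mathcal A$, list the pair $(\langle y,a,0\rangle_0,\langle y,a,A^*\rangle_{2\nu})$. Finally, let $K=r|\G|q^2$.

\subsection{Proof of Lemma~\ref{lem:gap}}

\paragraph{Completeness.}
Let $0=f_0,f_1,\dots,f_\nu=A^*$ be the partial sums of a solution, so that $f_i-f_{i-1}\in\{0,A_i\}$. In layer $t$, take the $|\G|q^2$ vertices whose middle two coordinates have the form $(z,f_{\lceil t/2\rceil}(z))$. For every $(y,a)$, the path with vertices $\langle y,a,f_{\lceil t/2\rceil}\rangle_t$ lies in this set.

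In particular, if some listed pair is not connected in $\Gamma$, then the input is a No instance. In that case we instead output $L^2$ disjoint paths with $r$ vertices each, one demand per path, and $K=1$. Otherwise the listed pairs are the demands.

\paragraph{Soundness.}
We first show that the two layers belonging to one subset act almost independently.

\begin{lemma}\label{lem:mix}
Let $y,a$ be independent and uniform in $\G$. For all $B,B'\subseteq\G$ and $\omega_0\in\F^4$,
\[
\Pr[y\in B,\ y+a\in B',\ \omega(a)=\omega_0]\le q^{-4}\,\frac{|B||B'|}{|\G|^2}+q^{-5}.
\]
\end{lemma}
\begin{proof}
The elements $y$ and $y'=y+a$ are independent and uniform. Write the indicator of $\omega(a)=\omega_0$ as an average over the additive characters of $\F^4$. The trivial character gives the first term. Every other character pulls back to a nontrivial additive character $\chi$ of $\G$, and $\chi(a^2)=\chi(y^2)\chi(y'^2)\chi(-2yy')$. The matrix with entries $|\G|^{-1/2}\chi(-2yy')$ is unitary. Hence $|\mathbb E[1_B(y)1_{B'}(y')\chi(a^2)]|\le|\G|^{-1/2}=q^{-5}$.
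\end{proof}

Consider a No instance and a set $S$ of at most $LK$ vertices. Let $\sigma_t(z,\zeta)\in[0,1]$ be the density of $S$ among the vertices of layer $t$ with middle coordinates $(z,\zeta)$. Then $\sum_{z,\zeta}\sigma_t(z,\zeta)\le Lrq\le pq$. Define $\agr_t(f)=q^{-1}\sum_z\sigma_t(z,f(z))$, and call $f$ \emph{heavy} in layer $t$ if $\agr_t(f)\ge p^{-7}$.

Fewer than $2p^8$ polynomials are heavy in any layer. Otherwise, take $2p^8$ of them. Any two agree at fewer than $\nu$ points, so the sum of $\sigma_t$ over the union of their graphs would be at least $2pq-2p^{16}\nu>pq$. Let $\mathcal H_0=\{0\}$, and for $i\ge1$ let $\mathcal H_i$ be the set of polynomials that are heavy in layer $2i-1$ or in layer $2i$. Thus $|\mathcal H_i|\le4p^8$.

Suppose that $S$ settles the demand $(y,a)$. By~\eqref{eq:behrend}, every edge of the settling path changes the first coordinate by $a$. So its vertices are $\langle y,a,f_{\lceil t/2\rceil}\rangle_t$, where $f_0=0$, $f_i-f_{i-1}\in\{0,A_i\}$, and $f_\nu(z)=A^*(z)$. Since this is a No instance, $f_\nu\ne A^*$. By considering the first $i$ with $f_i\notin\mathcal H_i$, if there is one, we see that one of two events occurs:
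\begin{enumerate}[(a)]
\item For some $i$ and some $f\in(\mathcal H_{i-1}+\{0,A_i\})\setminus\mathcal H_i$, both $\langle y,a,f\rangle_{2i-1}$ and $\langle y,a,f\rangle_{2i}$ lie in $S$.
\item Some $f\in\mathcal H_\nu\setminus\{A^*\}$ has $f(z)=A^*(z)$.
\end{enumerate}

We bound these events with $(y,a)$ uniform in all of $\G^2$. For (a), fix $i$ and $f$. Apply Lemma~\ref{lem:mix} to the uniform pair $(y+(2i-1)a,\,a)$, and sum over $\omega_0=(z,z',\mu,\mu')$. The map from $\omega_0$ to $(z,f(z')+\mu',z',f(z)+\mu)$ is a bijection of $\F^4$. So both vertices lie in $S$ with probability at most
\[
\agr_{2i-1}(f)\,\agr_{2i}(f)+1/q\le2p^{-14}.
\]
There are at most $8\nu p^8$ choices of $i$ and $f$, so (a) has probability at most $16\nu p^{-6}$. By Lemma~\ref{lem:mix}, each value of $z$ has probability at most $2/q$. So (b) has probability at most $8\nu p^{-10}$.

Restricting $a$ to $\mathcal A$ multiplies probabilities by at most $p^3$. Therefore $S$ settles at most a $24\nu p^{-3}\le1/L$ fraction of the demands.\qed

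\section{Sparse Selectors}\label{sec:sel}

A \emph{selector} is a labeled graph with four layers. The first layer is a single start vertex, and the last consists of \emph{outputs} numbered $0,\dots,P-1$. A \emph{route} is a path from the start to any output.

\begin{lemma}\label{lem:sel}
Let $P\ge2$, let $T$ be a positive multiple of $P^2$, and let $0\le\lambda<g$ be integers. There is an explicit selector $\Sel(P,T,g,\lambda)$ with $5P+1$ vertices, $2T/P+2P^2$ edges, and distinguished routes $R_0,\dots,R_{T-1}$ such that:
\begin{enumerate}[(i)]
\item $R_k$ ends at output $k\bmod P$.
\item The unique route of least $\theta$-cost is $R_k$, where $k$ is $\lfloor(\theta-\lambda)/g\rfloor$ truncated to $[0,T-1]$.
\item The displacement of $R_{k+1}$ exceeds that of $R_k$ by between $1$ and $8P$. Among all routes, $R_0$ has the least displacement and $R_{T-1}$ has the greatest.
\item Every route has displacement $O(T)$ and weight $O(gT^2)$.
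\end{enumerate}
\end{lemma}

We call $g$ the \emph{spacing}, $\lambda$ the \emph{shift}, and $\lambda+g,\dots,\lambda+(T-1)g$ the \emph{breakpoints} of the selector.

\begin{proof}
It suffices to treat $g=1$ and $\lambda=0$. The general case follows by changing each label $(v,w)$ to $(v,gw+\lambda v)$.

Let $e,d\in\{0,\dots,P-1\}$, $u,u'\in\{0,\dots,T/P^2-1\}$, and $\xi\in\{0,1\}$. The second layer consists of the pairs $(e,\xi)$ and the third of the pairs $[d,\xi]$. Write $\psi_h(i)=\sum_{k=1}^i(hk-\theta)$. We specify the edges and their labels through their $\theta$-costs:
\[
\begin{array}{lll}
\text{start}\to(e,u\bmod2)&\text{for each }u,e:&4P\,\psi_P(Pu+e),\\[2pt]
(e,\xi)\to[d,\xi]&\text{for each }e,d,\xi:&d(d+1)-(P-1-2d)Pe+P^3,\\[2pt]
[d,u'\bmod2]\to d&\text{for each }d,u':&4P\,\psi_{P^2}(u')-(P-1-2d)P^2u'-2d\theta.
\end{array}
\]
All displacements and weights are nonnegative integers. A route is a tuple $(u,e,d,u')$ with $u\equiv u'\pmod 2$, and its displacement is $4P(Pu+e+u')+2d$. For $k=P^2u+Pe+d$, let $R_k=(u,e,d,u)$. Items (i), (iii), and (iv) follow by inspection.

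For (ii), let $\phi(d,y)=d(d+1)+(P-1-2d)y$. Apart from the common term $P^3-(P-1)\theta$, a route costs
\begin{equation}\label{eq:cost}
4P\,\psi_P(Pu+e)+4P\,\psi_{P^2}(u')+\phi(d,\ \theta-P^2u'-Pe).
\end{equation}
Define the intervals $I(u,e)=P^2u+Pe+[0,P]$ and $I(u)=P^2u+[0,P^2]$. Suppose first that $0<\theta<T$, and let $R_{\lfloor\theta\rfloor}=(u^*,e^*,d^*,u^*)$. Since $\phi(d,y)-\phi(d-1,y)=2(d-y)$, this is the unique cheapest route with $(u,e,u')=(u^*,e^*,u^*)$.

Now consider a route with any other $(u,e,u')$, and let
\[
\eta=\operatorname{dist}(\theta,I(u,e))+\operatorname{dist}(\theta,I(u'))\ \ge\ \operatorname{dist}(\theta,P\Z)\ >\ 0.
\]
We compare its cost~\eqref{eq:cost} with that of $R_{\lfloor\theta\rfloor}$.
\begin{itemize}
\item By the definition of $\psi_h$, we have $\psi_h(i)-\psi_h(\lfloor\theta/h\rfloor)\ge\operatorname{dist}(\theta,[hi,h(i+1)])$. So the first two terms are larger by at least $4P\eta$.
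\item We have $\phi(0,y)=(P-1)y$ and $\phi(P-1,y)=(P-1)(P-y)$. So the last term for $R_{\lfloor\theta\rfloor}$ is at most $P\operatorname{dist}(\theta,P\Z)\le P\eta$.
\item The affine function $\phi(d,\cdot)$ is nonnegative at $0$ and at $P$, and its slope has absolute value at most $P$. So the last term for the other route is at least $-P\operatorname{dist}(\theta,I(u',e))$. If $u'=u$, this distance is at most $\eta$. Otherwise $|u-u'|\ge2$, so $\eta\ge P^2$ and the distance is at most $\eta+P^2\le2\eta$.
\end{itemize}
The other route is therefore more expensive by at least $4P\eta-P\eta-2P\eta>0$.

Finally, $R_0$ is the unique optimum at $\theta=1/2$ and has the least displacement, so it remains the unique optimum for $\theta<0$. The case $\theta>T$ is symmetric.
\end{proof}

\subsection{Selectors in Series}

We stagger the shifts so that a long run of selectors determines $\theta$ more precisely than a short run. Let $b$ be a power of two. For $0\le i<b$, let $\rev(i)$ be the number obtained by reversing the $\log_2 b$ bits of $i$.

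\begin{lemma}\label{lem:run}
Suppose that $b$ divides $g$ and $0\le\lambda<g/b$. Consider the selectors $\Sel(P,T,g,\lambda+\rev(i)g/b)$ for $k$ consecutive values of $i$. Let $V(\theta)$ be a nondecreasing function that strictly increases across each of their breakpoints. If $\theta$ is uniform in $[gT/2,gT)$, then $V(\theta)$ takes each value with probability at most $8/(kT)$.
\end{lemma}
\begin{proof}
The $k$ indices contain an aligned dyadic block of size $k'\ge k/4$. On this block, $\rev(i)$ runs over a full residue class modulo $b/k'$ in $\{0,\dots,b-1\}$. So within $[g,gT)$, the breakpoints include every point of an arithmetic progression with difference $g/k'$. Each level set of $V$ in $[gT/2,gT)$ thus has length at most $4g/k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exist}}

\begin{proof}
Let $b$ be a large power of two, $P=\lceil b^{5\eps}\rceil$, and $T=P^3$. Merge the outputs of $\Sel(P,T,b,\rev(i))$ into one vertex, and let $Q$ be the series composition of these graphs for $i=0,\dots,b-1$. We can take $X=O(bT)$ and $Z=O(b^2T^2)$.

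For shortcut sets, let $G$ be the lift of $Q$ to $\X=\Z_X\times\Z_Z$. For exact hopsets, lift to $\X=\Z_X$ and give an edge of weight $w$ the length $Z+w$. The lift of the $\theta$-optimal path through $Q$ is then the unique path, respectively the unique shortest path, between its endpoints. In the second case this remains true if directions are ignored, since a backward step adds at least $2Z$ to the length.

Choose the starting position uniformly, and choose $\theta$ uniformly in $[bT/2,bT)$. An added edge can join two vertices of this random path only if the path contains one fixed subpath. If that subpath crosses $k\ge1$ whole selectors, then by Lemma~\ref{lem:run} this has probability at most $8/(kT|\X|)$. So a set $H$ skips at most $8|H|/(T|\X|)$ selectors of the path in expectation.

The graph has $m\le4bP^2|\X|$ edges. If $|H|\le Pm/64$, then some path has at least $b/2$ selectors that no added edge skips, and the hopbound is at least $b/2$. Both $n$ and $m$ are at most $b^4P^{O(1)}$ in the first case and $b^2P^{O(1)}$ in the second. For small $\eps$ and large $b$ this gives $m^\eps\le P/64$, and the theorem follows.
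\end{proof}

\section{Hardness for Hopsets and Shortcut Sets}\label{sec:main}

In this section we prove Theorems~\ref{thm:exact} and~\ref{thm:shortcut}. We build and analyze one labeled graph $Q$, and obtain both theorems by lifting it.

\subsection{Reduction from Exact Cover}

Fix a constant $c\ge1$ and an \EC{} instance of size $\nu$, and let $r=2\nu+1$. Constants in $O(\cdot)$ may depend on $c$. We write $A\lesssim B$ if $A\le\nu^{O(1)}B$, where the exponent depends only on $c$.

\paragraph{Parameters.}
For $j=c,c-1,\dots,1$ in this order, apply Lemma~\ref{lem:gap} with
\[
L_j=204\,cr\nu\prod_{i=j+1}^{c}4W_i .
\]
This gives a graph $\Gamma_j$ with $W_j$ vertices, demands numbered $0,\dots,M_j-1$, and a threshold $K_j$. With the convention $W_{c+1}=1$, let
\[
P_j=2M_jK_jW_{j+1}\ \ (1\le j\le c),\qquad P_0=W_1P_1\cdots P_c,\qquad D_1=1,\qquad D_{j+1}=2M_jK_{j+1}\ \ (1\le j<c).
\]
All of these numbers are $\lesssim1$. Let $b$ be the least power of two that is at least $\nu^{C}$, where the constant $C$ is sufficiently large in terms of $c$. Let $\Delta$ be a positive integer, polynomially bounded in $\nu$, to be chosen later. The exponents hidden by $\lesssim$ do not depend on $b$ or $\Delta$, so we may assume that every hidden factor is at most $b$. Finally, let
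\[
T_0=\Delta P_0^3,\qquad T_j=bP_jT_{j-1},\qquad\Theta=T_c,\qquad g_j=\Theta/T_j .
\]
Note that $P_j^2$ divides $T_j$, and that $g_{j-1}/b=P_jg_j$.

\paragraph{Units and wires.}
For each integer $0\le\lambda<g_j$ we define a labeled graph $U_j(\lambda)$ with a source and a sink, called a \emph{level-$j$ unit}. The unit $U_0(\lambda)$ is $\Sel(P_0,T_0,g_0,\lambda)$ with its outputs merged into a sink.

For $j\ge1$, a \emph{wire} is a series composition of $b$ \emph{groups}, numbered $i=0,\dots,b-1$. Group $i$ is a series of $D_j$ copies of $U_{j-1}(\lambda+\rev(i)g_{j-1}/b)$. We build $U_j(\lambda)$ as follows.
\begin{enumerate}
\item Take one copy of the wire for each vertex of $\Gamma_j$. For each edge of $\Gamma_j$, join the end of the tail's wire to the beginning of the head's wire.
\item Add an \emph{entry selector} $\Sel(P_j,T_j,g_j,\lambda)$, whose start is the source of the unit. Join each output $d$ to the beginning of the wire of the first vertex of demand $d\bmod M_j$.
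\item Add an \emph{exit selector}, which is another copy of the same selector with its edges reversed and its labels unchanged. Its start is the sink of the unit. For each output $d$, join the end of the wire of the last vertex of demand $d\bmod M_j$ to $d$.
\end{enumerate}
All joining edges have label $(0,0)$. The level-$(j-1)$ units in the wires are the \emph{children} of the unit. Its \emph{own} edges are those outside its children, and its breakpoints are those of its own selectors. Our labeled graph is $Q=U_c(0)$.

\paragraph{Size.}
There are $N_j=\prod_{i=j+1}^cW_ibD_i$ level-$j$ units in $Q$. We chose the parameters so that $W_{j+1}D_{j+1}K_j=K_{j+1}P_j$. Hence
\begin{equation}\label{eq:Y}
Y:=N_jK_j\,bT_{j-1}\quad\text{has the same value for all }1\le j\le c.
\end{equation}
This will be the cost of each level in the Yes case. Taking $j=c$ shows that $\Delta b^c\le Y\lesssim\Delta b^c$.

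\begin{lemma}\label{lem:size}
The graph $Q$ has $O(Y)$ vertices and edges, and $|V(Q)|\lesssim b^c$. Every path in $Q$ has displacement $\lesssim\Delta b^c$ and weight $\lesssim(\Delta b^c)^2$.
\end{lemma}
\begin{proof}
The level-$0$ units have at most $4N_0T_0/P_0\le4N_1bT_0\le4Y$ edges in total. For $j\ge1$, a level-$j$ unit has $O(T_j/P_j+P_j^2+W_j^2)=O(bT_{j-1})$ own edges, which gives $O(Y)$ for the level. The selectors of a level-$j$ unit have $O(P_j)$ vertices, which is within the same bounds. Also $N_j\lesssim b^{c-j}$, so $|V(Q)|\lesssim b^c$.

A path meets $\lesssim b^{c-j}$ level-$j$ units. The own edges of each contribute displacement $O(T_j)$ and weight $O(g_jT_j^2)=O(\Theta T_j)$, and $T_j\lesssim\Delta b^j$.
\end{proof}

\paragraph{Optimal paths.}
A path that crosses a unit from source to sink uses one route in each of the unit's own selectors. We call this route, or pair of routes, the \emph{option} of the path in that unit. The \emph{$k$th standard option} uses $R_k$ in each selector. It is always available, because every demand is connected in $\Gamma_j$. We will use three properties.
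\begin{enumerate}[(P1)]
\item \emph{Options can be changed independently.} All wires of a unit are copies of one labeled graph. So after changing the option in a crossed unit, we can reroute through other wires and repeat in them what the path did in the old ones. The label of the path changes only by the change in the label of the option.

\item \emph{The position of an optimal path depends only on its layer.} By (P1) and Lemma~\ref{lem:sel}(ii), a crossing of a unit or wire is $\theta$-optimal exactly when it uses the cheapest option, which is standard, in every unit it crosses. Hence all $\theta$-optimal source--sink paths of $Q$ have the same accumulated label $\pi_\theta(t)$ on reaching layer $t$. Each level-$j$ unit with $j\ge1$ \emph{selects} the demand $k\bmod M_j$, where $k$ indexes its cheapest option. A $\theta$-optimal crossing uses the $r$ wires of a path for this demand, and any such path may be used.

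\item \emph{Wires see only the coarse digits of $\theta$.} All breakpoints of selectors inside the wires of $U_j(\lambda)$ lie in $(\lambda+P_jg_j\Z)\cap(0,\Theta)$. This is because all spacings and shift increments inside a wire are multiples of $g_{j-1}/b=P_jg_j$. In particular, there are at most $bT_{j-1}$ such breakpoints.
\end{enumerate}

\subsection{Analysis}

\subsubsection{Completeness}

Call a path of $Q$ \emph{tight} if it has minimum weight among the paths with the same endpoints and displacement. A tight path need not be $\theta$-optimal for any $\theta$, but it nearly is.

\begin{lemma}\label{lem:prox}
For every tight path $\Pi$ there is a $\theta$ such that $\Pi$ uses the option of least $\theta$-cost in all but $\lesssim1$ of the units it crosses.
\end{lemma}
\begin{proof}
Let $J=16\max_jP_j$. The displacements of consecutive standard options differ by at most $J$. Call a crossed unit \emph{low} at $\theta$ if its option has smaller displacement than the cheapest option at $\theta$, and \emph{high} if it has larger displacement. A unit that is neither uses the cheapest option, by (P1) and tightness.

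Suppose that a unit is low at $\theta$. Take the first standard option whose displacement exceeds the current one. By Lemma~\ref{lem:sel}(iii), the increase is between $1$ and $J$. This option is the unique cheapest one at some $\theta'\le\theta$. It has larger displacement than the current option, so it is strictly cheaper than the current option at $\theta$ too. Symmetrically, in a high unit we can decrease the displacement by between $1$ and $J$ while strictly decreasing the $\theta$-cost.

We claim that at no $\theta$ are there both $J$ low units and $J$ high units. Any two sequences of $J$ integers from $\{1,\dots,J\}$ have nonempty subsequences with equal sums. To see this, assume the first has the smaller total. Match each of its $J+1$ prefix sums with the least prefix sum of the second that is at least as large. The differences lie in $\{0,\dots,J-1\}$, so two of them coincide, which gives the subsequences. If the claim failed, we could therefore make some of the above changes so that the displacement is preserved and the $\theta$-cost drops. The weight would then drop, contradicting tightness.

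Next, any given integer is a breakpoint of only $\lesssim1$ crossed units. Indeed, a breakpoint of a level-$j$ unit determines its shift, which is the residue modulo $g_j$. The shift of a child determines both its group and the shift of its parent. So at most $\prod_{i>j}rD_i$ level-$j$ units on $\Pi$ have any given shift.

Now let $\theta$ range over $\Z+1/2$. For $\theta<0$ no unit is low, and for $\theta>\Theta$ no unit is high. If there are always fewer than $J$ low units, take $\theta>\Theta$. Otherwise take $\theta$ with fewer than $J$ low units at $\theta$ and at least $J$ at $\theta+1$. Then fewer than $J$ units are high at $\theta+1$. Any other unit that is high at $\theta$ has the breakpoint $\theta+1/2$. In both cases $\lesssim1$ units are low or high at $\theta$.
\end{proof}

\begin{lemma}\label{lem:complete}
For a Yes instance there is a family $\mathcal F$ of $O(Y)$ paths of $Q$ with the following property. For every tight path, there is a path with the same endpoints and label that is a concatenation of $\lesssim b$ edges and members of $\mathcal F$.
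\end{lemma}
\begin{proof}
Let $S_j$ be a set of at most $K_j$ vertices settling all demands of $\Gamma_j$. In each level-$j$ unit, consider each wire belonging to a vertex of $S_j$. For each label that occurs as the label of a $\theta$-optimal crossing of that wire, put one such crossing in $\mathcal F$. By (P3) there are at most $bT_{j-1}+1$ labels per wire. By~\eqref{eq:Y}, we get $|\mathcal F|\le2cY$.

Given a tight path $\Pi$, take $\theta$ from Lemma~\ref{lem:prox}. Call a unit containing an edge of $\Pi$ \emph{clean} if $\Pi$ crosses it $\theta$-optimally, and \emph{dirty} otherwise. A dirty unit either has an endpoint of $\Pi$ in its interior, or equals or contains one of the exceptional units of Lemma~\ref{lem:prox}. So there are $\lesssim1$ dirty units.

We split $\Pi$ into own edges of dirty units and crossings of maximal clean units. In each dirty level-$j$ unit, $\Pi$ uses $O(r)$ own edges and meets at most $rbD_j$ children. So there are $\lesssim b$ parts. A crossing of a level-$0$ unit has three edges. For $j\ge1$, we reroute a clean crossing through the wires of $S_j$, using (P2). The new crossing has the same label and consists of $r$ members of $\mathcal F$ and $O(r)$ edges.
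\end{proof}

\subsubsection{Soundness}

Consider the lift of $Q$ to $\X$, of either kind. A \emph{jump} is a path in this lift. Jumps will represent hopset edges.

\begin{lemma}\label{lem:sound}
Consider a No instance and a set $H$ of at most $\nu Y|\X|$ jumps. Choose $x\in\X$ and $\theta\in[\Theta/2,\Theta)$ independently and uniformly. With probability at least $2/3$, no $\theta$-optimal source--sink path of $Q$, lifted from $x$, is a concatenation of fewer than $(b/4)^c$ edges and jumps of $H$.
\end{lemma}

We begin by cutting the jumps into pieces. Fix a jump and a level $1\le j\le c$. For $j<c$, consider the level-$j$ units in which the jump uses an edge but which it does not cross. There are at most two. For $j=c$, consider $Q$ itself. In each wire of these units, the children crossed by the jump form a contiguous run. Each nonempty run, together with the positions of the jump at its two ends, is a \emph{level-$j$ piece}. There are at most $2r|H|$ level-$j$ pieces in total.

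Given $(x,\theta)$, a piece running from layer $t$ to layer $t'$ is \emph{active} if its end positions are $x+\pi_\theta(t)$ and $x+\pi_\theta(t')$. (For $\X=\Z_X$ we use only the displacement.) A wire is \emph{bought} if at least half of its children lie in active pieces of that wire. A unit of level $j\ge1$ is \emph{defeated} if its bought wires, viewed as vertices of $\Gamma_j$, settle the demand it selects. These definitions apply to all units of $Q$, whether or not an optimal path visits them.

\begin{lemma}\label{lem:defeat}
The expected number of defeated level-$j$ units is at most $34r\nu N_j/L_j$.
\end{lemma}
\begin{proof}
Consider a level-$j$ piece with $h$ children. It meets at least $h/D_j$ consecutive groups. For any $\theta$, its starting position is correct with probability $1/|\X|$. Its ending position is then correct only if the $\theta$-optimal displacement across these children takes one particular value. This displacement is nondecreasing in $\theta$ and strictly increases at each breakpoint of the children. By Lemma~\ref{lem:run}, the piece is active with probability at most $8D_j/(hT_{j-1}|\X|)$.

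Buying a wire requires covering $bD_j/2$ children. So the expected number of bought wires in all level-$j$ units is at most
\begin{equation}\label{eq:bought}
2r|H|\cdot\frac{8D_j}{T_{j-1}|\X|}\cdot\frac{2}{bD_j}\ \le\ \frac{32r\nu Y}{bT_{j-1}}\ =\ 32r\nu N_jK_j .
\end{equation}

Now fix a level-$j$ unit $U$ with shift $\lambda$. The points of $\lambda+P_jg_j\Z$ cut the line into \emph{cells}. The probability that $\theta$ lies in a cell not contained in $[\Theta/2,\Theta)$ is at most $4P_jg_j/\Theta=4/(bT_{j-1})\le1/L_j$.

Let $t_0$ be the layer where the first wires of $U$ begin, and let $x'=x+\pi_\theta(t_0)$. Since $x$ is uniform, $x'$ is independent of $\theta$. Condition on $x'$ and on a cell contained in $[\Theta/2,\Theta)$. By (P3), this fixes $x+\pi_\theta(t)$ in every layer occupied by the wires of $U$. It therefore fixes the set $S$ of bought wires of $U$. On the other hand, $\lfloor(\theta-\lambda)/g_j\rfloor$ is still uniform on $P_j$ consecutive integers. Since $M_j$ divides $P_j$, the selected demand is uniform.

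By Lemma~\ref{lem:gap}, the conditional probability that $U$ is defeated is at most $1/L_j$ if $|S|\le L_jK_j$. So it is always at most $1/L_j+|S|/(L_jK_j)$. We remove the conditioning, sum over $U$, and apply~\eqref{eq:bought}. This gives the bound $(2+32r\nu)N_j/L_j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
Let $E_j=\prod_{i=j+1}^c(bD_i/4)$, so that $N_j=E_j\prod_{i=j+1}^c4W_i$. By Lemma~\ref{lem:defeat} and the choice of $L_j$, the expected number of defeated level-$j$ units is at most $E_j/(6c)$. By Markov's inequality and a union bound, with probability at least $2/3$ there are fewer than $E_j/2$ defeated level-$j$ units for every $j$. Fix such a pair $(x,\theta)$.

Take any $\theta$-optimal source--sink path lifted from $x$, written as a concatenation of \emph{hops}, each an edge or a jump of $H$. Call a unit crossed by the path \emph{exposed} if no single hop crosses it. By convention, $Q$ is exposed. We show by downward induction that at least $E_j$ level-$j$ units are exposed. This holds for $j=c$, since $E_c=1$.

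Let $U$ be an exposed level-$j$ unit that is not defeated. By (P2), one of the wires that the path uses in $U$ is not bought. Suppose that a hop crosses a child in this wire. The hop is a jump, and either it does not cross $U$ or $j=c$. So the child lies in a level-$j$ piece of this jump, and the piece is active because the jump lies on our path. Since the wire is not bought, at least $bD_j/2$ of its children are exposed. There are at least $E_j/2$ choices of $U$, which gives at least $E_jbD_j/4=E_{j-1}$ exposed units at level $j-1$.

Each exposed level-$0$ unit has the end of a hop in its interior. So there are at least $E_0\ge(b/4)^c$ hops.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exact}}

Let $c=\lceil3/\eps\rceil$ and $\ell=b^c$. By Lemma~\ref{lem:size}, we can choose $X$ larger than every displacement, with $\Delta\ell\le X\lesssim\Delta\ell$. Let $B$ be four times a polynomially bounded integer that exceeds the weight of every path in $Q$.

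\paragraph{Directed graphs.}
Let $G$ be the lift of $Q$ to $\Z_X$, where an edge of weight $w$ has length $B+w$. It has $O(YX)$ edges. Since $G$ is layered, its shortest paths are exactly the lifts of tight paths.

For a Yes instance, add a hopset edge between the endpoints of every lift of every member of $\mathcal F$. By Lemma~\ref{lem:complete}, this is an exact hopset with $O(YX)$ edges and hopbound at most $b^2$.

For a No instance, take a hopset with at most $\nu YX$ edges, and represent each edge by a shortest path between its endpoints. Apply Lemma~\ref{lem:sound} to these jumps, and fix a pair $(x,\theta)$ satisfying its conclusion. The lifts from $x$ of the $\theta$-optimal source--sink paths share their endpoints, and they are the only shortest paths between these endpoints. So the exact hopbound is at least $(b/4)^c$.

\paragraph{Undirected graphs.}
Forget the directions in $G$. This creates new shortest paths, which we handle by adding a \emph{hub} $h_t$ for each layer $t$. Join $h_t$ to every vertex of layer $t$ by an edge of length $B/4$. Also join $h_t$ to each hub $h_{t+2^i}$, $i\ge0$, by an edge of length $2^iB$. The number of edges is still $O(YX)$.

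Consider distinct non-hub vertices $u,u'$ in layers $t\le t'$. A directed $u$--$u'$ path of $G$ has length less than $(t'-t)B+B/4$. Any other path that avoids the hubs has length at least $(t'-t+2)B$. A path through the hubs has length at least $(t'-t)B+B/2$, and this is attained with $O(\log|V(Q)|)$ edges.

So if $u$ reaches $u'$ in $G$, their shortest paths are unchanged. Every other pair, including a pair that contains a hub, has a shortest path with $O(\log|V(Q)|)$ edges. The bound for Yes instances follows. For No instances, a hopset edge on an exact path for the pair chosen above must represent a directed shortest path of $G$. Discarding all other hopset edges, we get the same lower bound as before.

\paragraph{Choosing the budget.}
First let $1\le\gamma<2$, and set
\[
\Delta=\left\lceil(b^2\ell^{2\gamma-2})^{1/(2-\gamma)}\right\rceil .
\]
In both constructions the graph has $n_0\le b\Delta\ell^2$ vertices. Let $s_0$ be a constant integer multiple of $YX$ that bounds both the number of edges and the size of the Yes hopset. Then $\Delta^2\ell^2\le s_0\le b\Delta^2\ell^2$, and so
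\[
n_0^\gamma\le b^2\Delta^\gamma\ell^{2\gamma}\le\Delta^2\ell^2\le s_0 .
\]
Add isolated vertices until there are $n=\lceil s_0^{1/\gamma}\rceil$ vertices. Then $s=\lfloor n^\gamma\rfloor$ lies in $[s_0,4s_0]$. Also $n\ge\ell$, so $b^3\le n^\eps$. Thus a Yes instance has $\beta^*(G,s)\le b^2\le n^\eps$.

Since $n$ is polynomial in $\nu$, there is a constant $\delta>0$ with $sn^\delta\le s\sqrt\nu\le\nu YX$. Moreover,
\[
\rho(n,s)=n/\sqrt s\ \le\ 2s_0^{(2-\gamma)/(2\gamma)}\ \le\ 2b^{1/2}(\Delta\ell)^{(2-\gamma)/\gamma}\ \le\ 4b^{5/2}\ell .
\]
So a No instance has $\beta^*(G,sn^\delta)\ge\ell/4^c\ge\rho(n,s)/b^3\ge\rho(n,s)\,n^{-\eps}$.

For $\gamma<1$, take the graph constructed for $\gamma=1$, say with $n'$ vertices, and pad it to $n=\lceil(n')^{1/\gamma}\rceil$ vertices. Then $n'\le s\le2n'$ and $\rho(n,s)=\sqrt s$, so both bounds follow after decreasing $\delta$. In all cases the reduction is deterministic and runs in polynomial time.\qed

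\subsection{Proof of Theorem~\ref{thm:shortcut}}

Take $c$ and $X$ as above, with $\Delta=1$. Let $Z\lesssim b^{2c}$ be an even integer that exceeds twice the weight of every path in $Q$. The graph $G$ has vertex set $V(Q)\times\Z_X\times\{0,\dots,Z-1\}$. It has two kinds of edges, each present whenever its head is in range:
\begin{itemize}
\item for each edge of $Q$ from $u$ to $u'$ with label $(v,w)$, the edges $(u,x,z)\to(u',x+v,z+w)$, of length $1+w$;
\item the \emph{slack edges} $(u,x,z)\to(u,x,z+2^i)$ for $i\ge0$, of length $2^i$.
\end{itemize}
The length of an edge is the increase in the layer plus the increase in $z$. So all paths between two given vertices have equal length, and every shortcut set is an exact hopset with the same hopbound.

For a Yes instance, add an edge across each copy in $G$ of each member of $\mathcal F$. This uses $O(YXZ)$ edges. Suppose that $(u,x,z)$ reaches $(u',x',z')$. Then $Q$ has a tight $u$--$u'$ path with displacement congruent to $x'-x$ modulo $X$ and weight at most $z'-z$. We follow the path given by Lemma~\ref{lem:complete}, which stays in range because weights are nonnegative. We finish with $O(\log Z)$ slack edges. The total is at most $b^2$ hops.

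For a No instance, take a shortcut set with at most $\nu YXZ$ edges, and represent each by a path of $G$. Those paths that use no slack edge are jumps in the lift of $Q$ to $\Z_X\times\Z_Z$. Apply Lemma~\ref{lem:sound} to them. Its conclusion has probability greater than $1/2$, so it holds for some $\theta$ and some starting position $(x,z)$ with $z<Z/2$.

Let $(v,w)$ be the label of the $\theta$-optimal source--sink paths. In $G$, the vertex $(\text{source},x,z)$ reaches $(\text{sink},x+v,z+w)$. Any path between these vertices projects to a path of $Q$ with displacement $v$ and weight at most $w$. That projection is $\theta$-optimal and has weight exactly $w$, so the path uses no slack edge. By Lemma~\ref{lem:sound}, this pair needs at least $(b/4)^c$ hops.

Finally, pad $G$ to $n$ vertices, where $n$ is a constant multiple of $YXZ\lceil\log Z\rceil$ that bounds the number of vertices, the number of edges, and the size of the Yes hopset. Since $\log Z=O(\log\nu)$, we have $b^c\le n\le b^{4c+1}$, and $n^{1+\delta}\le n\sqrt\nu\le\nu YXZ$ for some constant $\delta>0$. The Yes hopbound is at most $b^2\le n^\eps$. The No hopbound is at least $(b/4)^c\ge n^{1/4}/b\ge n^{1/4-\eps}$.\qed

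\begin{thebibliography}{BGJRW12}\small

\bibitem[Beh46]{Beh46} F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA}, 1946.

\bibitem[BGJRW12]{BGJRW12} A.~Bhattacharyya, E.~Grigorescu, K.~Jung, S.~Raskhodnikova, and D.~P. Woodruff. Transitive-closure spanners. \emph{SIAM J. Comput.}, 2012.

\bibitem[BH23]{BH23} G.~Bodwin and G.~Hoppenworth. Folklore sampling is optimal for exact hopsets: Confirming the $\sqrt n$ barrier. In \emph{FOCS}, 2023.

\bibitem[BW23]{BW23} A.~Bernstein and N.~Wein. Closing the gap between directed hopsets and shortcut sets. In \emph{SODA}, 2023.

\bibitem[Car83]{Car83} P.~J. Carstensen. \emph{The complexity of some problems in parametric linear and combinatorial programming}. PhD thesis, University of Michigan, 1983.

\bibitem[CG88]{CG88} B.~Chor and O.~Goldreich. Unbiased bits from sources of weak randomness and probabilistic communication complexity. \emph{SIAM J. Comput.}, 1988.

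\bibitem[CJMN25]{CJMN25} P.~Chalermsook, Y.~Jiang, S.~Mukhopadhyay, and D.~Nanongkai. Shortcuts and transitive-closure spanners approximation. arXiv:2502.08032, 2025.

\bibitem[Coh00]{Coh00} E.~Cohen. Polylog-time and near-linear work approximation scheme for undirected shortest paths. \emph{J. ACM}, 2000.

\bibitem[DKN25]{DKN25} M.~Dinitz, A.~Koranteng, and Y.~Nazari. Approximation algorithms for optimal hopsets. arXiv:2502.06522, 2025.

\bibitem[EW20]{EW20} F.~Eisenbrand and R.~Weismantel. Proximity results and faster algorithms for integer programming using the Steinitz lemma. \emph{ACM Trans. Algorithms}, 2020.

\bibitem[Gao26]{Gao26} S.~Gao. Mathematics and efficiency of Song's CVP hardness reduction. arXiv:2610.39211, 2026.

\bibitem[Hes03]{Hes03} W.~Hesse. Directed graphs requiring large numbers of shortcuts. In \emph{SODA}, 2003.

\bibitem[HP21]{HP21} S.-E. Huang and S.~Pettie. Lower bounds on sparse spanners, emulators, and diameter-reducing shortcuts. \emph{SIAM J. Discrete Math.}, 2021.

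\bibitem[HRZ26]{HRZ26} B.~Haeupler, A.~Roeyskoe, and Z.~Zhang. Better diameter bounds for efficient shortcuts and a structural criterion for constructiveness. arXiv:2602.10747, 2026.

\bibitem[HXX25]{HXX25} G.~Hoppenworth, Y.~Xu, and Z.~Xu. New separations and reductions for directed hopsets and preservers. In \emph{SODA}, 2025.

\bibitem[Kar72]{Kar72} R.~M. Karp. Reducibility among combinatorial problems. In \emph{Complexity of Computer Computations}, 1972.

\bibitem[KP22]{KP22} S.~Kogan and M.~Parter. New diameter-reducing shortcuts and directed hopsets: Breaking the $\sqrt n$ barrier. In \emph{SODA}, 2022.

\bibitem[MS01]{MS01} K.~Mulmuley and P.~Shah. A lower bound for the shortest path problem. \emph{J. Comput. Syst. Sci.}, 2001.

\bibitem[UY91]{UY91} J.~D. Ullman and M.~Yannakakis. High-probability parallel transitive-closure algorithms. \emph{SIAM J. Comput.}, 1991.

\bibitem[VXX24]{VXX24} V.~Vassilevska Williams, Y.~Xu, and Z.~Xu. Simpler and higher lower bounds for shortcut sets. In \emph{SODA}, 2024.

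\end{thebibliography}

\end{document}
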